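\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\is}{\mathrm{is}}
\newcommand{\Ru}{\mathfrak{Ru}}
\newcommand{\Qu}{\mathfrak{Qu}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ho}{\mathcal{H}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\title[Isotopy-twisted Gromov--Taubes invariants]{Gromov--Taubes invariants twisted by isotopy classes, and knot surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

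\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We refine the Gromov--Taubes invariants of a closed symplectic $4$-manifold by recording the isotopy classes of the holomorphic curves and of the links formed by disjoint holomorphic tori. The refinement is a deformation invariant, and it specializes to Spano's invariants twisted by surface bundles. It also goes beyond Seiberg--Witten theory on simply connected manifolds: for $n\geq 2$, the symplectic deformation class of the knot surgery manifold $E(n)_K$ determines $K$, up to mirror image and orientation, among hyperbolic fibered knots. This gives infinitely many homeomorphic, simply connected symplectic $4$-manifolds with the same Seiberg--Witten invariants, no two of which are deformation equivalent. Along the way we show that a pseudo-Anosov knot monodromy is determined by the periods and linking numbers of its periodic orbits.
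\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gromov--Taubes series $\GT(X,\omega)$ of a closed symplectic $4$-manifold is a weighted count of embedded pseudoholomorphic curves. Taubes proved that it is unchanged under deformations of $\omega$ \cite{Ta1}, and that it agrees with the Seiberg--Witten invariant when $b_2^+>1$ \cite{Ta2}. The only topological feature of a curve that it records is its homology class.

Spano \cite{Sp} twisted the weights by a surface bundle $\pi\colon W\to X$. His main theorem \cite[Theorem 1.1]{Sp} states that the resulting series $\GT_\pi(X,\omega)$ is again a symplectic invariant. For $X=S^1\times Y$ he identified it with a product of twisted Reidemeister torsions. These twistings depend on the homotopy classes of the curves. If $X$ is simply connected, every bundle with fiber of genus at least $2$ is trivial, and the twisting adds nothing.

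The standard simply connected test case is the knot surgery of Fintushel and Stern \cite{FS1}. To a fibered knot $K\subset S^3$ it associates a symplectic manifold $(E(n)_K,\omega_K)$ homeomorphic to the elliptic surface $E(n)$. For $n\geq2$ its Seiberg--Witten and Gromov--Taubes series equal $(1-t)^{n-2}\Delta_K(t)$, so they see only the Alexander polynomial \cite{FS1,IP}. Fintushel and Stern conjectured that the diffeomorphism type of $E(2)_K$ determines $K$. Akbulut \cite{Ak} showed that mirror images must be identified; see \cite{Do} for a discussion of the problem.

This paper is motivated by two questions.

\begin{Question}\label{Q1}
Can the Gromov--Taubes invariants be twisted so as to give new information about simply connected manifolds?
\end{Question}

\begin{Question}\label{Q2}
Does the symplectic manifold $(E(n)_K,\omega_K)$ determine $K$?
\end{Question}

Section \ref{S2} recalls the results of Taubes that we need. In Section \ref{S3} we weight each curve by its isotopy class. More importantly, we weight each collection of disjoint tori by the isotopy class of the whole collection, which is not determined by those of its members. This defines an invariant $\GT^{\is}(X,\omega)$, and we prove the following strengthening of Spano's theorem.

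\begin{Thm}\label{T1}
For every closed symplectic $4$-manifold, $\GT^{\is}(X,\omega)$ is independent of the generic almost complex structure and is constant along any path of symplectic forms. It determines $\GT_\pi(X,\omega)$ for every surface bundle $\pi$.
\end{Thm}

Section \ref{S4} concerns mapping tori. We show that the monodromy of a hyperbolic fibered knot can be reconstructed from the periods and linking numbers of its periodic orbits (Theorem \ref{T3}). In Section \ref{S5} we read these numbers from $\GT^{\is}(E(n)_K,\omega_K)$.

Say that $(X,\omega)$ and $(X',\omega')$ are \emph{deformation equivalent} if, for some diffeomorphism $f\colon X\to X'$, the forms $\omega$ and $f^*\omega'$ are joined by a path of symplectic forms. Our main result answers Question \ref{Q1}, and answers Question \ref{Q2} for hyperbolic knots.

\begin{Thm}\label{T2}
Let $n\geq2$, and let $K$ and $K'$ be hyperbolic fibered knots. Then $(E(n)_K,\omega_K)$ is deformation equivalent to one of $(E(n)_{K'},\pm\omega_{K'})$ if and only if $K'$ is isotopic, as an unoriented knot, to $K$ or to its mirror image.
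\end{Thm}

\begin{Cor}\label{C1}
Let $n\geq 2$.
\begin{enumerate}
\item There are infinitely many symplectic manifolds homeomorphic to $E(n)$, no two of them deformation equivalent, such that any two are related by a homeomorphism matching their canonical classes and Seiberg--Witten invariants.
\item Either the diffeomorphism type of $E(n)_K$ determines $K$, up to mirror image and orientation, among hyperbolic fibered knots, or some $E(n)_K$ carries two symplectic forms with the same first Chern class that are not deformation equivalent.
\end{enumerate}
\end{Cor}

We know of no earlier simply connected examples as in (1). Fintushel and Stern \cite{FS2} distinguished symplectic manifolds with equal Seiberg--Witten invariants by passing to finite covers. The inequivalent forms of McMullen and Taubes \cite{MT} are distinguished by their canonical classes. The non-isotopic forms of \cite{LWXZ,LZ} are related by diffeomorphisms, so they are deformation equivalent in our sense. In higher dimensions, McDuff \cite{McD} and Smith--Ward \cite{SW} refined curve counts by homotopy-theoretic data.

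The analysis behind Theorem \ref{T1} is entirely that of Taubes. The algebraic identity at a bifurcation is Spano's, and he also used the isotopies along a cobordism to compare his weights. The correspondence between tori and periodic orbits comes from \cite{IP,Hu}, and the use of a holomorphic $2$-form to confine curves is adapted from Lee and Parker \cite{LP}. Theorem \ref{T3} relies on a construction of Fried \cite{Fr}. It is in the spirit of the results of Boyle--Handelman \cite{BH} and Barthelm\'e--Frankel--Mann \cite{BFM}, which recover dynamics from other data attached to periodic orbits.

We do not treat non-hyperbolic knots or $E(1)$, and we do not decide whether the manifolds in Theorem \ref{T2} are diffeomorphic.

\section{Review of the Gromov--Taubes invariants}\label{S2}

Let $J$ be a generic almost complex structure compatible with $\omega$. For $A\in H_2(X)$ put $d_A=A\cdot A+\langle c_1(X),A\rangle$. Let $\M_A(J)$ be the finite set of connected embedded $J$-holomorphic curves in class $A$ through $d_A/2$ generic points; it is empty if $d_A<0$. The linearized Cauchy--Riemann operator gives each such curve a sign $\epsilon(C)$.

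Call $A$ \emph{toroidal} if it is not torsion and $A\cdot A=\langle c_1(X),A\rangle=0$. The curves in a toroidal class are tori with trivial normal bundle. Fix a toroidal class $A$ that is primitive modulo torsion. An oriented torus has \emph{degree} $m$ if its class is $mA$ modulo torsion. By positivity of intersections, distinct holomorphic tori of positive degree are disjoint.

A nonzero class $\iota\in H^1(C;\Z/2)$ defines a double cover $C_\iota\to C$ and a flat real line bundle. Twisting the linearized operator by this bundle gives another sign. Let $I(C)$ be the set of those $\iota$ for which this sign is $-1$. Write $C_4\to C$ for the cover with deck group $H_1(C;\Z/2)$. It is a double cover of each $C_\iota$.

The next statement collects \cite[Proposition 5.2 and Lemmas 5.8--5.11]{Ta1}; see also \cite[\S2.2 and \S3.4]{Sp}.

\begin{Thm}[Taubes]\label{Taubes}
Let $(\omega_t,J_t)_{t\in[0,1]}$ be a generic path of symplectic forms and compatible almost complex structures, with a generic path of point constraints.
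\begin{enumerate}
\item If $A$ is not toroidal, the spaces $\M_A(J_t)$ form a compact oriented one-dimensional cobordism from $\M_A(J_0)$ to $\M_A(J_1)$.
\item If $A$ is primitive and toroidal, the tori of degree at most $N$ move by an isotopy preserving $\epsilon$ and $I$, except at finitely many times. At each such time one of the following occurs.
\begin{enumerate}
\item Two tori with opposite signs and the same set $I$ converge smoothly to one embedded torus, and are absent on the other side.
\item A torus $C$ persists with constant sign, and one class $\iota$ enters or leaves $I(C)$. On one side there is a further torus $\overline C$, which converges smoothly to $C_\iota$. Evaluate $I(C)$ on that side. Then $\epsilon(\overline C)=\epsilon(C)$ if $\iota\in I(C)$, and $\epsilon(\overline C)=-\epsilon(C)$ otherwise. The set $I(\overline C)$ consists of the class of $C_4\to C_\iota$ if $|I(C)\setminus\{\iota\}|$ is odd, and is empty otherwise.
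\end{enumerate}
\end{enumerate}
\end{Thm}

\section{Isotopy-twisted Gromov--Taubes invariants}\label{S3}

\subsection{Definition of $\GT^{\is}$}
For a non-toroidal class $A$, set
\[
\Ru^{\is}(A)=\sum_{C\in\M_A(J)}\epsilon(C)\,[C],
\]
in the free abelian group on the isotopy classes of embedded oriented surfaces in $X$.

Now let $A$ be primitive and toroidal.

\begin{Def}
A \emph{configuration} is a finite unordered family, with repetitions allowed, of orientation-preserving covering maps from $T^2$ onto embedded oriented tori of positive degree in $X$. The maps are taken up to reparametrization, and any two images must be equal or disjoint. The union of the images is the \emph{support}.

Let $U\to C$ be a tubular neighborhood of an embedded oriented torus. Suppose that the support meets $U$ in a torus $C'\subset U\setminus C$, possibly in $C$, and nowhere else. Suppose also that $C'\to C$ is an orientation-preserving covering of degree $1$ or $2$. Composing every map whose image is $C'$ with this covering gives a new configuration. We call this move a \emph{collapse}. Two configurations are \emph{equivalent} if they are related by ambient isotopies and collapses.
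\end{Def}

Let $\mathcal R(J)$ be the ring of formal power series with one variable $y_u$ for each covering $u$ of a $J$-holomorphic torus of positive degree. It is graded by the degree of $u_*[T^2]$. Put $x_u=1+y_u$. Following the pattern of the generating functions of Taubes and Spano, set
\begin{equation}\label{weight}
P(C)=\Bigl(x_C\;x_{C_4}^{\lfloor |I(C)|/2\rfloor}\prod_{\iota\in I(C)}x_{C_\iota}^{-1}\Bigr)^{\epsilon(C)}\in\mathcal R(J).
\end{equation}
Each monomial in the $y_u$ is a configuration.

\begin{Def}
Expand $\prod_C P(C)$, the product being over all $J$-holomorphic tori of positive degree, and replace each monomial by its equivalence class. The result is a formal sum $\Qu^{\is}(A)$, with finitely many terms in each degree. We write $\GT^{\is}(X,\omega)$ for the collection of all the $\Ru^{\is}(A)$ and $\Qu^{\is}(A)$.
\end{Def}

\subsection{Proof of the symplectic invariance}

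\begin{proof}[Proof of Theorem \ref{T1}]
The isotopy class of a curve is locally constant on the cobordism of Theorem \ref{Taubes}(1). Hence $\Ru^{\is}(A)$ is invariant.

For $\Qu^{\is}(A)$, discard the terms of degree greater than $N$. By isotopy extension, nothing changes between the exceptional times of Theorem \ref{Taubes}(2). Let $t_0$ be an exceptional time. As $t\to t_0$ from either side, each torus converges to a covering of a $J_{t_0}$-holomorphic torus. This defines a homomorphism $\mathcal R(J_t)\to\mathcal R(J_{t_0})$ of the truncated rings. It changes each monomial by an isotopy and at most one collapse. So it suffices to check that $\prod P(C)$ has the same image from both sides.

In case (a), the weights of the two tori have inverse images. In case (b), let $I_0=I(C)\setminus\{\iota\}$, let $e\in\{0,1\}$ be the parity of $|I_0|$, and put
\[
\Theta=\bigl(x_{C_4}^{\,e}\,x_{C_\iota}^{-1}\bigr)^{\epsilon(C)}.
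\]
By \eqref{weight}, adding $\iota$ to $I_0$ multiplies the weight of $C$ by $\Theta$. The image of $P(\overline C)$ is $(x_{C_\iota}x_{C_4}^{-e})^{\epsilon(\overline C)}$. This is $\Theta^{-1}$ if $\iota\in I(C)$ on the side of $\overline C$, and $\Theta$ otherwise. In both cases $P(C)P(\overline C)$ has the same image as the weight of $C$ on the other side.

It remains to recover $\GT_\pi$, which is a polynomial expression in Spano's $\Ru_\pi$ and $\Qu_\pi$ \cite[\S3.3]{Sp}. The first is obtained from $\Ru^{\is}$ by replacing $[C]$ with his weight $\GT_W(\pi^*C)$, which is an isotopy invariant. The second consists of the coefficients of $\prod_C P_\pi(C)$, where $P_\pi(C)$ is \eqref{weight} with $x_u$ replaced by $\GT_X(u^*W)$. The coefficient of $y_u$ in \eqref{weight} is the exponent of $x_u$, and $\GT_X(u^*W)$ depends only on the homotopy class of $u$. Since collapses are homotopies, this product is determined by the terms of $\Qu^{\is}(A)$ that consist of a single map.
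\end{proof}

\subsection{Rigid links}
A \emph{link} is a configuration of embeddings with distinct images. We call it \emph{rigid} if it admits no collapse in which $C'\to C$ has degree $2$, and none in which $C$ lies in the support. In words, no component is a $2$-cable and no two components are parallel.

\begin{Cor}\label{rigid}
Let $L$ be a rigid link with ordered components. The sum of $\epsilon(C_1)\cdots\epsilon(C_k)$ over all ordered links $(C_1,\dots,C_k)$ of $J$-holomorphic tori isotopic to $L$ is a deformation invariant.
\end{Cor}

\begin{proof}
Every collapse that is not an isotopy is of one of the two excluded kinds. A rigid link admits neither kind. It is not the result of either kind, since they produce a non-injective map or a repeated image. So its equivalence class is its isotopy class.

The coefficient of $y_C$ in $P(C)$ is $\epsilon(C)$. Hence the coefficient of this class in $\Qu^{\is}(A)$ is the unordered version of the sum. To get the ordered version, multiply by the number of orderings of $L$ isotopic to the given one.
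\end{proof}

\section{Mapping tori and linking numbers of periodic orbits}\label{S4}

Let $K$ be a hyperbolic fibered knot with exterior $Y$. By Thurston's classification, the interior of $Y$ is the mapping torus of a pseudo-Anosov map $\psi$ of a closed surface $\Sigma$, restricted to the complement of a fixed point $\infty$. The invariant foliations have $k\geq1$ prongs at $\infty$. A point is \emph{regular} if it is neither $\infty$ nor a singularity.

We use the following standard facts \cite{FLP}. In the flat coordinates given by the foliations, $\psi$ is $(x,y)\mapsto(\lambda x,y/\lambda)$, where $\lambda>1$ is the dilatation. No leaf joins two non-regular points, and the foliations are minimal. The map $\psi^n$ has $(1+o(1))\lambda^n$ fixed points. Periodic points are dense.

Let $\Or$ be the set of periodic orbits other than $\infty$. We view $\gamma\in\Or$ as an oriented knot in $Y\subset S^3$, and write $|\gamma|$ for its period. A finite integer combination $\alpha=\sum a_i\gamma_i$ is \emph{balanced} if $\sum a_i|\gamma_i|=0$. The linking numbers of $\gamma$ with the meridian and longitude of $K$ are $0$ and $|\gamma|$. So a balanced combination has zero linking number with every curve in $\partial Y$.

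\begin{Thm}\label{T3}
Let $K$ and $K'$ be hyperbolic fibered knots. Suppose that a bijection $\gamma\mapsto\gamma'$ from $\Or$ to $\Or'$ preserves periods, and that
\[
|\lk(\alpha',\gamma')|=|\lk(\alpha,\gamma)|
\]
whenever $\alpha$ is balanced and $\gamma$ does not occur in $\alpha$. Then there is a homeomorphism $(\Sigma,\infty)\to(\Sigma',\infty')$ conjugating $\psi$ to $\psi'$ or to its inverse.
\end{Thm}

\subsection{Two lemmas on linking numbers}
The \emph{index} of a nondegenerate periodic orbit is the Lefschetz index of its return map. The first lemma is a simple case of the Chebotarev theorem for flows \cite{PP}.

\begin{Lemma}\label{equi}
Let $\gamma_1,\dots,\gamma_r\in\Or$ be distinct and let $v\in(\Z/2)^r$.
\begin{enumerate}
\item For all large $n$ there is a regular orbit $\delta$ of period $n$ with $\lk(\delta,\gamma_i)\equiv v_i$ for all $i$.
\item If the $\gamma_i$ include all singular orbits, the index of such an orbit depends only on $v$ and the parity of $n$.
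\end{enumerate}
\end{Lemma}

\begin{proof}
Let $E$ be the union of a nonempty set of the $\gamma_i$. The linking number with $E$ modulo $2$ defines a double cover of $Y\setminus E$. It corresponds to a lift $\widetilde\psi$ of $\psi$ to a connected branched double cover of $\Sigma$. This lift is pseudo-Anosov with dilatation $\lambda$, so $\widetilde\psi^n$ also has $(1+o(1))\lambda^n$ fixed points.

A point of an orbit $\delta$ of period $n$ has two fixed lifts if $\lk(\delta,E)$ is even, and none otherwise. Points of smaller period are negligible. Hence the average of $(-1)^{\lk(\delta,E)}$ over the orbits of period $n$ tends to $0$. As this holds for every $E$, the linking vectors equidistribute in $(\Z/2)^r$, which gives (1).

The index of $\delta$ is $-1$ if the unstable line field is orientable along $\delta$, and $+1$ otherwise. This depends only on the class of $\delta$ in $H_1(Y\setminus\bigcup\gamma_i;\Z/2)$, which is determined by $v$ and the parity of $n$.
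\end{proof}

The second lemma is Fried's construction \cite{Fr}. Let $D\subset\Sigma$ be an embedded quadrilateral with consecutive vertices $v,z_1,w,z_2$. Suppose that $\psi^a$ fixes $v$ and maps the side $vz_1$ onto $vz_2$, and that $\psi^b$ fixes $w$ and maps $wz_2$ onto $wz_1$. Let $\alpha_D$ be the closed orbit of length $a+b$ through $z_1$, minus the closed orbits of lengths $a$ and $b$ through $v$ and $w$. We assume that $D$ avoids $\infty$, except that $v=\infty$ is allowed. In that case the orbit through $v$ is replaced by the curve in $\partial Y$ swept out in time $a$ by a prong. Let $\#_D(\gamma)$ be the number of points of $\gamma$ in $D$, where two boundary points identified by $\psi^a$ or $\psi^b$ count once.

\begin{Lemma}\label{fried}
If $\gamma\in\Or$ avoids the vertices, then $\lk(\alpha_D,\gamma)=\pm\#_D(\gamma)$. The sign depends only on the orientation of $D$ given by the order of its vertices. Every regular point is interior to arbitrarily small such quadrilaterals consisting of regular points.
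\end{Lemma}

\begin{proof}
Push the sides $vz_1$ and $wz_2$ slightly off $\gamma$, and move their images accordingly. Flow these two sides for times $a$ and $b$. The two resulting strips and $D$ form a $2$-chain with boundary $\pm\alpha_D$. The strips miss $\gamma$, and $\gamma$ crosses $D$ always in the same direction. This proves the formula.

For the last assertion, take a small flat rectangle around the given point, with two opposite corners at periodic points $v$ and $w$. Scale its coordinates so that $v=(0,0)$ and $w=(1,1)$. Let $a$ and $b$ be large even multiples of the periods. On the relevant thin subrectangles, $\psi^a$ and $\psi^b$ are diagonal affine maps fixing $v$ and $w$. The equations $z_2=\psi^a z_1$ and $z_1=\psi^bz_2$ then have the solution
\[
z_1=\Bigl(\frac{\lambda^b-1}{\lambda^{a+b}-1},\ \frac{1-\lambda^{-b}}{1-\lambda^{-a-b}}\Bigr).
\]
Here $z_1$ is close to $(0,1)$ and $z_2$ is close to $(1,0)$.
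\end{proof}

\subsection{Homoclinic families}
The prongs at $\infty$ extend to $k$ stable and $k$ unstable \emph{rays}. They cut a neighborhood of $\infty$ into $2k$ \emph{quadrants}, each with flat coordinates $x,y\geq0$. The map $\psi$ permutes the quadrants, all with the same period $q$. A point $z\neq\infty$ is \emph{homoclinic} if it lies on an unstable ray and on a stable ray. Let $\lambda^{u(z)}$ and $\lambda^{s(z)}$ be its distances from $\infty$ along these rays. Then $u(\psi z)=u(z)+1$ and $s(\psi z)=s(z)-1$.

We will use the closing lemma in the following form. Consider an itinerary that follows homoclinic orbits $h_1,\dots,h_r$ in cyclic order, and makes a long passage near $\infty$ between each one and the next. For a given entry quadrant, the lengths for which a passage leaves along a prescribed unstable ray form a residue class modulo $q$, if there are any. Each such itinerary is followed by exactly one closed orbit, because the corresponding return map is affine and hyperbolic.

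Take $r=1$. Let $z$ be homoclinic and let $Q$ be a quadrant adjacent to its stable ray. Suppose that $n$ is large and that $\psi^nQ$ is adjacent to the unstable ray of $z$. We obtain an orbit $\delta_n$ of period $n$. Its points near $\infty$ lie in the quadrants $\psi^tQ$, and have coordinates
\begin{equation}\label{coord}
(\log_\lambda x,\log_\lambda y)=(u(z)-n+t,\ s(z)-t)+o(1)\qquad(n\to\infty).
\end{equation}
We call $(\delta_n)$ a \emph{family}, and the $\psi$-orbit of $Q$ its \emph{type}. The index $n$ runs over a residue class modulo $q$, and we ignore finitely many terms. A homoclinic orbit $h$ has at most two families, one for each side of its stable ray. Let $Z_h$ be their union.

Call a sequence of distinct orbits $\delta_j\in\Or$ \emph{convergent} if $|\lk(\alpha,\delta_j)|$ is eventually constant for every balanced $\alpha$.

\begin{Lemma}\label{conv}
A sequence of distinct orbits is convergent if and only if its counting measures converge, on compact subsets of $\Sigma\setminus\{\infty\}$, to the counting measure of a nonempty finite list of homoclinic orbits, with repetitions allowed.
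\end{Lemma}

\begin{proof}
Suppose that the measures converge to such a list. For large $j$, the class of $\delta_j$ in the complement of $\alpha$, relative to a collar of $\partial Y$, is the sum of the homoclinic orbits. Since $\lk(\alpha,\cdot)$ vanishes on the collar, the sequence is convergent.

Conversely, let $(\delta_j)$ be convergent. By Lemma \ref{fried}, it has boundedly many points in each compact set of regular points. So it makes boundedly many passages through fixed small neighborhoods of $\infty$ and of the singular orbits. Let $n_{j,\sigma}$ be the total number of turns that $\delta_j$ makes along the singular orbit $\sigma$. If $\alpha$ is balanced and avoids these neighborhoods, then
\[
\lk(\alpha,\delta_j)=\sum_\sigma n_{j,\sigma}\lk(\alpha,\sigma)+O(1).
\]
By Lemma \ref{equi} there are differences $\alpha_\tau$ of regular orbits of equal period such that the matrix $(\lk(\alpha_\tau,\sigma))$ is the identity modulo $2$. Choose the neighborhoods to avoid them. The matrix is invertible over $\mathbb Q$, so the $n_{j,\sigma}$ are bounded.

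Thus the counting measures are locally bounded on $\Sigma\setminus\{\infty\}$. Any subsequential limit is invariant and integer valued, so it is a sum of orbits that are closed and discrete in $\Sigma\setminus\{\infty\}$. None of them is periodic, since otherwise the distinct orbits $\delta_j$ would spend an unbounded time near it. So they are homoclinic. Every orbit other than $\infty$ leaves a fixed neighborhood of $\infty$, so their number is finite and positive.

Finally, the mass of the limit at a regular point is $\lim_j|\lk(\alpha_D,\delta_j)|$ for all sufficiently small $D$ around that point. So the limit does not depend on the subsequence.
\end{proof}

Let $(\delta_n)$ be a family, and let $Q$ be a quadrant of its type. Choose a point $w=(x_0,y_0)\in Q$ of $\delta_n$ near the middle of its passage. By \eqref{coord}, $\delta_{n+q}$ has points
\[
z_1\sim(\lambda^{-q}x_0,\,y_0),\qquad z_2=\psi^qz_1\sim(x_0,\,\lambda^{-q}y_0),
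\]
where $\sim$ means that the ratios of the coordinates tend to $1$. The orbits of $w$ and $z_2$ follow each other for $n$ steps, so $\psi^n$ maps the segment $wz_2$ onto $wz_1$. Let $D_n$ be the quadrilateral with vertices $\infty,z_1,w,z_2$. Let $c\subset\partial Y$ be the closed curve swept out by a prong in time $q$. Lemma \ref{fried} gives
\begin{equation}\label{jump}
\lk(\delta_{n+q}-\delta_n-c,\gamma)=\pm\#_{D_n}(\gamma),
\end{equation}
with a sign independent of $n$. The quadrilaterals $D_n$ shrink to $\infty$.

\begin{Lemma}\label{families}
A bijection as in Theorem \ref{T3} takes families onto families, up to finitely many terms. In particular $q=q'$.
\end{Lemma}

\begin{proof}
Let $Z_h$ be nonempty. Any enumeration of it is convergent, and so is its image. Suppose that the limit of the image consists of $r\geq2$ homoclinic orbits. In each term, transfer any multiple of $q$ steps from one passage to another, using at most half of the first passage. By the closing lemma this enlarges the image to a sequence with the same limit and with unboundedly many terms of equal period. The preimage of the enlarged sequence is convergent and contains $Z_h$, so its limit is $h$. It therefore lies eventually in $Z_h$, which has at most two terms of each period. This is a contradiction. Hence the image of $Z_h$ lies eventually in a single $Z_{h'}$.

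Fix $\gamma\in\Or$. By \eqref{jump}, the points $(n,\lk(\delta_n,\gamma))$ of a family eventually lie on a line of slope $\lk(c,\gamma)/q$. We claim that two families of the same homoclinic orbit give different lines. They enter along the same stable ray, on opposite sides. So the difference of two of their terms is homologous, in the complement of $\gamma$, to a curve $\bar c\subset\partial Y$ crossing $c$ once. The period and $\lk(\cdot,\gamma)$ are independent linear forms on $H_1(\partial Y)$. Their values on $\bar c$ are therefore not proportional to their values on $c$, which proves the claim.

The combination $\delta_{n+q}-2\delta_n+\delta_{n-q}$ is balanced, and for large $n$ it has zero linking number with $\gamma$. So the points $(n,\lk(\delta_n',\gamma'))$ are eventually collinear. They lie on at most two distinct parallel lines, hence eventually on one. Thus a family is mapped into a family. The same argument applies to the inverse bijection.
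\end{proof}

\subsection{Reconstruction of the monodromy}

\begin{proof}[Proof of Theorem \ref{T3}]
Counting periodic points gives $\lambda=\lambda'$. The proof has three steps.

\smallskip
\emph{Step 1: an order relation.}
Let $\delta$ and $\eta$ be distinct families. Write $\eta_m\prec\delta_n$ if $\#_{D_n}(\eta_m)\neq0$, where $D_n$ is built from $\delta$. For $M$ much larger than $m$ and $n$, \eqref{jump} gives
\[
\#_{D_n}(\eta_m)=\bigl|\lk(\delta_{n+q}-\delta_n-\delta_{M+q}+\delta_M,\ \eta_m)\bigr|.
\]
The combination on the right is balanced, so the bijection preserves $\prec$.

Let $m-n$ be fixed and $n$ large. If the types differ, $\eta_m\prec\delta_n$ fails. Suppose that they agree. Up to a negligible error, $D_n$ is the part of the rectangle $[0,x_0]\times[0,y_0]$ in a sector that is a fundamental domain for $\psi^q$ on $Q$. Every $\psi^q$-orbit that meets the rectangle meets this part of it. So $\eta_m\prec\delta_n$ if and only if $\eta_m$ has a point in $Q$ whose coordinates are both smaller than those of $w$. This holds when $m-n$ is large. Hence the families of the type of a given quadrant $Q$ correspond to the families of the type of a single quadrant $Q'$.

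Let $W^u_i$ and $W^s_i$ be the rays bounding $\psi^iQ$, for $i\in\Z$. Let $\Ho$ be the set of homoclinic points lying on some $W^u_i$ and some $W^s_j$. For $z\in W^u_i\cap W^s_j$ put
\[
a(z,i,j)=\tfrac1q\bigl(u(z)-i,\ s(z)+j\bigr)\in\R^2,
\]
and let $P$ be the set of these points. It has the following properties.
\begin{itemize}
\item $P$ is invariant under $\Z^2$.
\item $P$ is dense. Indeed, by minimality, high backward iterates of any stable segment cross any given unstable segment.
\item A point of $P$ determines $(z,i,j)$ up to the action of $(z,i,j)\mapsto(\psi z,i+1,j+1)$.
\item Points of $P$ in distinct $\Z^2$-orbits differ modulo $\Z$ in both coordinates.
\end{itemize}

To $(z,i,j)$ attach the family defined by $z$ and $\psi^jQ$, together with the index $n=i-j$. This identifies $P/\Z(1,-1)$ with the set of pairs consisting of a family of the given type and an integer in its residue class. Translation by $(1,0)$ replaces $n$ by $n-q$. By \eqref{coord}, the points of $\delta_n$ in $Q$ have logarithmic coordinates $q\,(a(z,i,j)+(l,-l))+o(1)$, with $l\in\Z$. So if $a$ and $b$ represent $\eta_m$ and $\delta_n$, the relation $\eta_m\prec\delta_n$ becomes $f(a,b)\geq0$, where
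\[
f(a,b)=\lfloor b_1-a_1\rfloor+\lfloor b_2-a_2\rfloor .
\]
We have therefore obtained a bijection $P/\Z(1,-1)\to P'/\Z(1,-1)$ that commutes with translations and preserves the index $n$. Applying the preceding description to translates of $a$ and $b$, we see that it also preserves $f$ on pairs in distinct $\Z^2$-orbits.

\smallskip
\emph{Step 2: the orders along the rays.}
Translate $P$ and $P'$ so that two corresponding points are at the origin. In every other $\Z^2$-orbit, exactly one class modulo $(1,-1)$ satisfies $f(0,a)=0$. This class has a unique representative in the open unit square. We get a bijection between dense subsets of the square. It preserves the product order, because for $a,b$ in the square, $f(a,b)=0$ exactly when $a_1<b_1$ and $a_2<b_2$.

Of two incomparable points, one is northwest of the other. If $b$ and $\tilde b$ are comparable, and both are incomparable with $a$, then they lie on the same side of $a$. So whether the bijection preserves or reverses the northwest relation on a pair $(a,b)$ is unchanged when one point is replaced by a comparable one, provided that the pair stays incomparable. By density, nearby pairs are joined by a few such replacements. The space of all pairs in the square with $a$ northwest of $b$ is open and connected. Hence the northwest relation is either always preserved or always reversed.

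In the first case the bijection preserves the order of each coordinate. In the second it interchanges the two orders. Replacing $\psi'$ by its inverse interchanges the coordinates of $P'$ and does not change $n$, so we may assume the first case. Extending by translations, we get a $\Z^2$-equivariant bijection $P\to P'$ that preserves $n$ and the order of each coordinate.

Since $n=i-j$ is preserved, the image of $a(z,i,j)$ is $a'(z',i,j)$ for a unique $z'\in\Ho'$. By equivariance, $z'$ depends only on $z$. Thus $\theta(z)=z'$ is a bijection $\Ho\to\Ho'$ with $\theta\psi=\psi'\theta$. It takes the points on each ray $W^u_i$ or $W^s_j$ to those on the corresponding ray, preserving their order.

\smallskip
\emph{Step 3: continuity.}
Let $I$ be an initial segment of $W^s_0$ ending in $\Ho$, and let $I'$ be the corresponding segment in $\Sigma'$. There is a constant $c_1$ such that an unstable segment of length at most $\lambda$ meets $I$ at most $c_1$ times. By minimality, there is $c_2$ such that every unstable segment of length $c_2$ in $\Sigma'$ meets $I'$. So if two points of $\Ho$ are at a distance in $[1,\lambda]$ along $W^u_i$, their images are at distance at most $(c_1+1)c_2$ along the corresponding ray. Applying powers of $\psi$, we conclude that $\theta$ is Lipschitz along the unstable rays. The same holds along the stable rays, and for $\theta^{-1}$.

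The rays are dense. So two points of $\Ho$ at flat distance $d$ are joined by a staircase of segments of the rays, with corners in $\Ho$ and length at most $2d$. Therefore $\theta$ is bi-Lipschitz for the flat metrics. As $\Ho$ is dense, $\theta$ extends to a homeomorphism $\Sigma\to\Sigma'$ conjugating $\psi$ to $\psi'$. It sends $\infty$ to $\infty'$, because it preserves the order along the rays.
\end{proof}

\section{Knot surgery manifolds}\label{S5}

\subsection{The symplectic structure}
Fix $n\geq2$. Let $B$ be the compact hyperelliptic curve $y^2=x^{2n}+1$, and let $T^2=\mathbb C/\Z[i]$, with coordinate $s+it$. We realize $E(n)$ as the minimal resolution of $(B\times T^2)/\pm1$. Let $F$ be the fiber over $x=0$. The form $x^{n-2}y^{-1}dx\wedge(ds+i\,dt)$ induces a holomorphic $2$-form $\kappa$ with no zeros outside $F$. After rescaling $\kappa$, there is a coordinate $z=re^{i\vartheta}$ such that
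\[
\kappa=d(z^{n-1})\wedge(ds+i\,dt)
\]
on a neighborhood $\{r\leq4\}\times T^2$ of $F$. Take a K\"ahler form that equals $\Omega+ds\wedge dt$ on this neighborhood, where $\Omega$ is the pull-back to $E(n)$ of an area form on $\mathbb{CP}^1$.

Represent the monodromy of $K$ by an area-preserving map $\phi$ of its fiber surface, equal to the identity near the boundary. The manifold $X_K=E(n)_K$ is obtained by replacing $\{r<1\}\times T^2$ with the product of the $s$-circle and the mapping torus of $\phi$, whose circle coordinate is $t$. We write $Y$ for this mapping torus together with the collar $1\leq r\leq4$. The form $\Omega$ extends over $S^1\times Y$ as the fiberwise area form, and the K\"ahler form extends as $\omega_K=\Omega+ds\wedge dt$. By Moser's argument, the deformation class does not depend on the representative $\phi$.

The manifolds $E(n)\setminus F$ and $X_K$ are simply connected. The class of $F$ in $X_K$ is primitive, and the canonical class is dual to $(n-2+2g(K))F$ \cite{FS1,IP}. From now on, degrees of tori are taken with respect to $F$.

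\subsection{Holomorphic tori}
Let $K$ be hyperbolic. A function $H$ on $Y$ defines a flow, which is tangent to the kernel of $\Omega-dH\wedge dt$ and increases $t$ at unit speed. The following smoothing of $\psi$ is of a standard kind; compare \cite{CC}.

\begin{Lemma}\label{model}
Given $N$, we can choose $\phi$ and $H$, with $H=\operatorname{Im}z^{n-1}$ for $r\geq2$, so that all closed orbits of length at most $N$ are nondegenerate and the simple ones are as follows.
\begin{enumerate}
\item The regular orbits of $\psi$ of period at most $N$, with their indices.
\item Orbits in a thin solid torus around a singular orbit $\gamma$. Each winds $d$ times around $\gamma$, where $d$ divides the number of prongs. If $|\gamma|\leq N$, orbits with $d=1$ exist, and they all have the same index.
\item \emph{Peripheral} orbits, lying in a collar of $\partial Y$ disjoint from the preceding ones. Some form \emph{twist pairs}: two orbits of opposite indices that are parallel in the complement of all the others. The rest have index $-1$ and period dividing $k$, and at least one of these has period $1$.
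\end{enumerate}
\end{Lemma}

\begin{proof}
A rotation of a collar can be moved from $\phi$ to $H$, so it suffices to describe the return map. Near a $p$-pronged periodic orbit, in area-preserving polar coordinates, $\psi$ is the time-one map of a constant multiple of $r^2\cos p\vartheta$, composed with a permutation of discs that preserves this function. The return map of the permutation is a rotation by a multiple of $2\pi/p$. In tiny discs replace the Hamiltonian by $\rho(r)\cos p\vartheta$, with $\rho$ increasing and $\rho=r^p$ near $0$.

If the rotation is trivial, add a small linear function near $0$. This produces $p-1$ saddles and no extremum. If it is nontrivial, add a small multiple of $r^2$ near $0$. This produces one extremum, of index $+1$, and $p$ saddles. For a small enough perturbation, the closed flow lines around the extremum have period greater than $pN$. If the discs are small enough, an orbit of period at most $N$ that meets them stays in the region where the map has the form just described. It therefore consists of critical points. This gives (1) and (2).

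At $\infty$ use the Hamiltonian $\rho(r)\cos k\vartheta+\eta(r)$. Here $\rho$ vanishes near $0$, and $\eta$ is small and equal to a multiple of $r^2$ near $0$. Choose them so that there is one extremum, at $0$, together with $k$ saddles, and so that the closed flow lines are slow. On the $z$-disc use the same shape of Hamiltonian with $n-1$ in place of $k$, interpolating to $\operatorname{Im}z^{n-1}$. It has $n-1\geq1$ fixed saddles.

Remove small discs around these two extrema. Join the resulting boundary circles by a monotone twist annulus, whose total twisting is chosen to give the monodromy of $K$. The annulus contains finitely many circles of periodic points of period at most $N$. A small Hamiltonian perturbation replaces each circle by a twist pair. This gives (3).
\end{proof}

\begin{Prop}\label{tori}
For the data of Lemma \ref{model}, there are a symplectic form joined to $\omega_K$ by a path of symplectic forms and a generic compatible almost complex structure with the following property. Up to an ambient isotopy, the holomorphic tori of degree at most $N$ are the products $T_\gamma=S^1\times\gamma$, for the orbits $\gamma$ listed in that lemma. The degree of $T_\gamma$ is $|\gamma|$, and its sign is the index of $\gamma$.
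\end{Prop}

\begin{proof}
Let $\rho(r)$ be nondecreasing, with $\rho=0$ for $r\leq2$, $\rho>0$ for $r>2$, and $\rho=1$ for $r\geq3$. Put $G=\rho(r)\operatorname{Re}z^{n-1}$, extended by zero over the rest of $Y$. The form $dG\wedge ds-dH\wedge dt$ on $S^1\times Y$ equals $\operatorname{Re}\kappa$ for $r\geq3$. So it extends to a closed form $\beta_1$ on $X_K$. Where $r\geq 2$ we have
\[
dG\wedge dH=\Bigl(\rho\,|(n-1)z^{n-2}|^2+\frac{n-1}{r}\,\rho'\,(\operatorname{Re}z^{n-1})^2\Bigr)\,r\,dr\wedge d\vartheta .
\]
Hence $\beta_1^2$ is positive for $r>2$ and on the rest of $E(n)$, and vanishes on the remaining inner region, where $G=0$. Moreover
\[
\Omega^2=\Omega\wedge\beta_1=\omega_K\wedge\beta_1=0,\qquad\omega_K\wedge\Omega\geq0 .
\]
So $a\omega_K+b\Omega+c\beta_1$ is symplectic whenever $a>0$ and $b\geq0$. In particular, if $\beta=\Omega+\beta_1$ and $0<\varepsilon<1$, then
\[
\omega_\varepsilon=\beta+\varepsilon(\omega_K-\Omega)
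\]
is joined to $\omega_K$ by a path of symplectic forms.

On $S^1\times Y$ let $V=\ker ds\cap\ker dt$, and let $V^\perp$ be its $\beta$-orthogonal complement. The restriction of $\beta$ to $V^\perp$ is a nonnegative multiple of $ds\wedge dt$, positive exactly where $\beta_1^2>0$. Define $J$ on $V$ to be $\Omega$-compatible and independent of $s$, and on $V^\perp$ to be the lift of $J\partial_s=\partial_t$. Then $J$ is $\omega_\varepsilon$-compatible for every $\varepsilon$, and $\beta$-compatible where $r>2$.

The form $\beta$ is symplectic on $E(n)\setminus\{r<3\}$, so $J$ extends over this compact set as a $\beta$-compatible structure. For small $\varepsilon$, polar decomposition turns the extension into a nearby $\omega_\varepsilon$-compatible structure, without changing it on $S^1\times Y$. We now have $\beta(v,Jv)\geq0$ everywhere. For $v\neq0$, equality holds only in the inner region, and only if $v\in V^\perp$. There $V^\perp$ is spanned by $\partial_s$ and the direction of the flow.

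Since $\int_F\beta=0$, every nonconstant component of a $J$-holomorphic stable map in a class $mF$ is tangent to this plane field. So it covers some $T_\gamma$. The class of $T_\gamma$ is $|\gamma|F$, because $\gamma$ is homologous in $Y$ to $|\gamma|$ meridians.

The normal operator of $T_\gamma$ has the form $\partial_s+L$, where $L$ is the self-adjoint asymptotic operator of $\gamma$. On any cover, its kernel consists of $s$-independent periodic solutions of the linearized flow. So all unbranched covers of total degree at most $N$ are regular. The sign of $T_\gamma$ is the index of $\gamma$ by \cite[\S2.6]{Hu}.

Finally, perturb $J$ to a generic structure. By Gromov compactness, every torus of degree at most $N$ is then close to an unbranched cover of some $T_\gamma$. By regularity it is the corresponding cover of the perturbation of $T_\gamma$. Being embedded, it is that perturbation itself.
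\end{proof}

\subsection{Linking numbers from the twisted invariants}
Call an integer combination $\alpha$ of disjoint tori in $X_K$ \emph{balanced} if its total degree is zero. As $X_K$ is simply connected, there is then a unique class $\ell_\alpha\in H^1(X_K\setminus\alpha;\Z)$ whose value on the meridian of each torus is the coefficient of that torus. If $D$ is a torus disjoint from $\alpha$, let $\ell(\alpha,D)\geq0$ generate the subgroup $\ell_\alpha(H_1(D))\subset\Z$. This number is a diffeomorphism invariant of the oriented link.

For the tori of Proposition \ref{tori} we have
\begin{equation}\label{linking}
\ell\Bigl(\sum a_iT_{\gamma_i},\,T_\gamma\Bigr)=\Bigl|\lk\Bigl(\sum a_i\gamma_i,\,\gamma\Bigr)\Bigr| .
\end{equation}
Indeed, the $s$-circle and the meridian of $K$ are contractible in $E(n)\setminus F$, so $\ell_\alpha$ vanishes on them. Up to sign, its restriction to $Y\setminus\bigcup\gamma_i$ is therefore the linking number with $\sum a_i\gamma_i$.

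\begin{Prop}\label{match}
Suppose that $K$ and $K'$ are hyperbolic, and that $(X_K,\omega_K)$ is deformation equivalent to $(X_{K'},\pm\omega_{K'})$. Then there is a bijection $\Or\to\Or'$ as in Theorem \ref{T3}.
\end{Prop}

\begin{proof}
Replacing $(\omega,J)$ by $(-\omega,-J)$ reverses the orientations of the tori and changes neither their signs nor the numbers $\ell$. So the same proof works for both signs, and we take the positive one. The diffeomorphism preserves the canonical class, which is a positive multiple of the primitive class $F$. Hence it preserves degrees.

\smallskip
\emph{Step 1: test links.}
Let $M$ be large, and in particular at least the period of every singular orbit of $\psi$ and $\psi'$. List the elements of $\Or$ of period at most $M$ as $\gamma_1,\dots,\gamma_R$, with periods $m_1\leq\dots\leq m_R$. Let $v_1,\dots,v_{2R+2}$ be a list in which the zero vector and each standard basis vector of $(\Z/2)^R$ appear twice.

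Choose distinct odd primes $N_1,\dots,N_{2R+2}$, so large that Lemma \ref{equi}(1) applies to $\gamma_1,\dots,\gamma_R$ for every vector. Also require them to exceed $M$ times the largest number of prongs of $\psi$ or $\psi'$. Apply Proposition \ref{tori} to both knots with $N=\max N_j$. We identify the tori with the orbits.

A \emph{test link} is an ordered link $(C_0,\dots,C_R,D_1,\dots,D_{2R+2})$ in which $C_0$, $C_i$ and $D_j$ have degrees $1$, $m_i$ and $N_j$, and
\begin{equation}\label{test}
\ell(C_i-m_iC_0,\,D_j)\equiv(v_j)_i\pmod2\qquad(i,j\geq1).
\end{equation}
Every test link is rigid. Indeed, $C_0$ and the $D_j$ have odd degree, so they are not $2$-cables. If some $C_i$ with $i\geq1$ were a $2$-cable, the $i$-th row of \eqref{test} would vanish. Parallel components have equal degrees, so they could only occur among the $C_i$. They would then give two equal rows or a zero row.

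In the count of Corollary \ref{rigid}, the test links that contain a member of a twist pair cancel. To see this, replace the first such component by its partner, which by rigidity is not already in the link. This is an involution that preserves the isotopy class and changes the sign. We discard these links. By the choice of the primes, all the $D_j$ are then regular orbits.

\smallskip
\emph{Step 2: the components of a test link.}
Consider a test link for either knot. Define $\overline C_i$, in the $\Z/2$-vector space spanned by the orbits of the pseudo-Anosov map, as follows. It is $d\gamma$ if $C_i$ winds $d$ times around $\gamma$, where $d=1$ for a regular orbit. It is $0$ if $C_i$ is peripheral. The linking number of a peripheral orbit with $D_j$ is a fixed multiple of the odd number $N_j$. So, modulo $2$,
\[
\lk(C_i,D_j)-\lk(\overline C_i,D_j)
\]
is independent of $j$. By \eqref{linking} and \eqref{test}, no nonempty sum of the vectors
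\[
b_i=\overline C_i+m_i\overline C_0\qquad(1\leq i\leq R)
\]
has constant linking number with the $D_j$ modulo $2$. In particular the $b_i$ are linearly independent.

The vector $b_i$ involves only orbits of period at most $m_i$. So if a test link exists for $K'$, then for each $m\leq M$ the map $\psi'$ has at least as many orbits of period at most $m$ as $\psi$.

Suppose that these numbers are all equal, as is the case for $K$ itself. Then the $b_i$ with $m_i\leq m$ form a basis of the span of the orbits of period at most $m$. For $m=1$, this forces the vectors $\overline C_i$ of the components of degree $1$ to consist of $0$ and all the fixed points, each occurring once. For $m\geq2$, it forces those of degree $m$ to be the distinct orbits of period exactly $m$. So $(C_0,\dots,C_R)$ is \emph{complete}: it consists of one peripheral fixed point and one orbit with $d=1$ over each orbit of period at most $M$.

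\smallskip
\emph{Step 3: the count for $K$ is nonzero.}
Take any complete $(C_0,\dots,C_R)$ for $K$, with the prescribed degrees. Such tuples exist by Lemma \ref{model}. The $b_i$ form a basis, so \eqref{test} prescribes exactly the numbers $\lk(\gamma_i,D_j)$ modulo $2$, in a way that depends only on $v_j$. By Lemma \ref{equi}(1), orbits $D_j$ with these linking numbers exist. By Lemma \ref{equi}(2), the sign of $D_j$ depends only on $v_j$. Each vector occurs twice, so $\prod_j\epsilon(D_j)=1$.

By Lemma \ref{model}, the product $\prod_i\epsilon(C_i)$ is the same for all complete tuples. Thus test links exist for $K$, and all of them have the same sign.

\smallskip
\emph{Step 4: the bijection.}
By Corollary \ref{rigid}, the given diffeomorphism takes some test link for $K$ to a link isotopic to a test link for $K'$, where neither contains a member of a twist pair. Step 2 then gives an inequality between the numbers of periodic orbits. Exchanging the roles of the two knots gives equality. So both links are complete.

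Their peripheral components correspond. Indeed, $C_i$ is peripheral if and only if
\[
\ell(N_jD_{j'}-N_{j'}D_j,\ C_i)=0\quad\text{for all }j\neq j' .
\]
This holds for a peripheral orbit because the combination is balanced. It fails for any other component, because $\overline C_i$ is then a nonempty sum of the $b$'s, whose linking number with $D_j$ modulo $2$ is not constant.

The remaining components give a bijection between the orbits of period at most $M$ of $\psi$ and of $\psi'$. It preserves periods and, by \eqref{linking}, the numbers $|\lk(\alpha,\gamma)|$. For each $M$ there are finitely many such bijections, and each restricts to one for any smaller $M$. A diagonal argument gives a bijection $\Or\to\Or'$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that the manifolds are deformation equivalent. By Proposition \ref{match} and Theorem \ref{T3}, the monodromies of the punctured fibers are conjugate up to inversion. So the knot complements are homeomorphic. By the theorem of Gordon and Luecke \cite{GL}, a homeomorphism of $S^3$ takes $K$ to $K'$.

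For the converse, the map $(z,s,t)\mapsto(z,-s,-t)$ extends holomorphically over $E(n)$. As in \cite{Ak}, it identifies $X_K$ with the manifold built from $\phi^{-1}$, which is the monodromy of a mirror image. Similarly, $(z,s,t)\mapsto(\bar z,s,-t)$ extends antiholomorphically, and identifies $X_K$ with the manifold built from the reversed knot. After averaging the K\"ahler form, the first map preserves the symplectic form and the second changes its sign.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Kanenobu \cite{Ka} constructed infinitely many hyperbolic fibered knots of genus $2$ with the same Alexander polynomial. Their knot surgery manifolds are related by homeomorphisms preserving the canonical class \cite{IP}. These homeomorphisms preserve $F$, and hence the Seiberg--Witten series. Now (1) follows from Theorem \ref{T2}.

For (2), let $f\colon X_K\to X_{K'}$ be a diffeomorphism, where the knots are not equivalent up to mirror image and orientation. It preserves orientation, because the signature is nonzero. The Seiberg--Witten basic classes are multiples of $F$, and the extreme ones are the canonical class and its negative. So one of the forms $\pm f^*\omega_{K'}$ has the same first Chern class as $\omega_K$. By Theorem \ref{T2} it is not deformation equivalent to $\omega_K$.
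\end{proof}

Two questions remain open.
\begin{enumerate}
\item Does Theorem \ref{T2} hold for all prime fibered knots? For satellite knots, our proof would need a replacement for Theorem \ref{T3} that also recovers how the Nielsen--Thurston pieces are glued.
\item Is $\GT^{\is}(X,\omega)$ determined, up to diffeomorphism, by the smooth manifold $X$ and the canonical class? A positive answer would prove the Fintushel--Stern conjecture, up to mirror image, among hyperbolic fibered knots. A negative answer would give inequivalent symplectic forms with the same first Chern class.
\end{enumerate}

\begin{thebibliography}{LWXZ}

\bibitem[Ak]{Ak} S. Akbulut, \emph{Variations on Fintushel--Stern knot surgery on 4-manifolds}, Turkish J. Math. 26 (2002).

\bibitem[BFM]{BFM} T. Barthelm\'e, S. Frankel and K. Mann, \emph{Orbit equivalences of pseudo-Anosov flows on 3-manifolds}, arXiv:2211.10505.

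\bibitem[BH]{BH} M. Boyle and D. Handelman, \emph{Orbit equivalence, flow equivalence and ordered cohomology}, Israel J. Math. 95 (1996).

\bibitem[CC]{CC} A. Cotton-Clay, \emph{Symplectic Floer homology of area-preserving surface diffeomorphisms}, Geom. Topol. 13 (2009).

\bibitem[Do]{Do} S. Donaldson, \emph{A problem in 4-manifold topology}, note on the author's web page.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FS1]{FS1} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, \emph{Nondiffeomorphic symplectic 4-manifolds with the same Seiberg--Witten invariants}, Geom. Topol. Monogr. 2 (1999).

\bibitem[Fr]{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[GL]{GL} C. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989).

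\bibitem[Hu]{Hu} M. Hutchings, \emph{Lecture notes on embedded contact homology}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. 26 (2014).

\bibitem[IP]{IP} E.-N. Ionel and T. Parker, \emph{Gromov invariants and symplectic maps}, Math. Ann. 314 (1999).

\bibitem[Ka]{Ka} T. Kanenobu, \emph{Infinitely many knots with the same polynomial invariant}, Proc. Amer. Math. Soc. 97 (1986).

\bibitem[LP]{LP} J. Lee and T. Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007).

\bibitem[LWXZ]{LWXZ} J. Lin, W. Wu, Y. Xie and B. Zhang, \emph{Dax invariants, light bulbs, and isotopies of symplectic structures}, preprint (2025).

\bibitem[LZ]{LZ} H. Lou and S. Zhang, \emph{Infinitely many nonisotopic symplectic forms on the four-torus}, arXiv:2612.10462.

\bibitem[McD]{McD} D. McDuff, \emph{Examples of symplectic structures}, Invent. Math. 89 (1987).

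\bibitem[MT]{MT} C. McMullen and C. Taubes, \emph{4-manifolds with inequivalent symplectic forms and 3-manifolds with inequivalent fibrations}, Math. Res. Lett. 6 (1999).

\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{The Chebotarov theorem for Galois coverings of Axiom A flows}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem[SW]{SW} I. Smith and A. Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324.

\bibitem[Sp]{Sp} G. Spano, \emph{Twisted Gromov and Lefschetz invariants associated with bundles}, arXiv:1605.00624.

\bibitem[Ta1]{Ta1} C. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996).

\bibitem[Ta2]{Ta2} C. Taubes, \emph{Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.

\end{thebibliography}

\end{document}
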